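# Homogenization without periodicity: invariance principles for non-reversible walks in exponentially time-mixing media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider uniformly elliptic Markov processes in a space-time stationary medium whose correlations decay exponentially in time. We assume no reversibility, smallness, periodicity, regeneration structure or uniformity of mixing. In every dimension we prove a law of large numbers and annealed and quenched invariance principles. The results cover all environments with a spectral gap and the contact process throughout its supercritical phase. They also remove spatial periodicity from the Piatnitski–Zhizhina homogenization theorem for non-symmetric convolution operators: the limit is an SPDE whose noise vanishes in spatially ergodic media. A counterexample shows that exponential mixing cannot be replaced by arbitrary stretched-exponential mixing.

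## 1. Introduction and results

### 1.1. Previous work

Piatnitski and Zhizhina [PZ] studied

$$\partial_tu^\varepsilon=\varepsilon^{-d-2}\int a\Big(\frac{x-y}\varepsilon\Big)\mu\Big(\frac x\varepsilon,\frac y\varepsilon;\frac t{\varepsilon^2}\Big)\big(u^\varepsilon(y,t)-u^\varepsilon(x,t)\big)dy,\qquad u^\varepsilon(\cdot,0)=u_0,\tag{1}$$

with a non-symmetric kernel that is periodic in space and mixing in time. They obtained an SPDE in the limit. Their invariant density and correctors come from exponential relaxation on the torus. Without periodicity, (1) leads to the general problem of a non-reversible walk in a dynamic random environment. The principal known results are as follows.

- **Independent or uniformly mixing environments.** Invariance principles are known for environments independent in space and time [RS]. They are also known under mixing conditions that are uniform in the past, or in the past observed along a path [DKL, RV, BV].
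- **Weak interaction.** Invariance principles hold for weak disorder [BK] and for perturbations that are small compared with a spectral gap [ABF].
- **Non-uniform mixing.** Blondel, Hilário and Teixeira [BHT] proved a law of large numbers in $d=1$ under polynomial decoupling in time. Allasia [A] extended it to finite-range jumps. The paper [BHT] leaves open the fluctuations under general mixing hypotheses, and its monotonicity argument is one-dimensional.
- **Additional structure.** An annealed central limit theorem holds under a "random Markov property" [ABBT]. For the supercritical contact process, see [B] for laws of large numbers and [MV] for the central limit theorem in $d=1$.

We prove the full diffusive limit, in all dimensions, from an averaged covariance bound.

### 1.2. Setting

Let $|\cdot|$ be the sup norm. The state space is $\mathbb Z^d\times S$, where $S$ is a standard Borel space with a probability measure $\nu$. Write $[\xi]\in\mathbb Z^d$ for the *cell* of a state $\xi$, and put $\nu_x=\delta_x\otimes\nu$. For lattice walks, $S$ is a point. For processes on $\mathbb R^d$, $S=[0,1)^d$ with Lebesgue measure.

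The environment $\omega=(\omega_{t,x})_{(t,x)\in\mathbb Z\times\mathbb Z^d}$ belongs to a product space and has a shift-invariant law $\mathbb P$. The step from time $t$ to $t+1$ has a kernel $P_t(\xi,\cdot)$ that is a measurable, shift-covariant function of $(\omega_{t,x})_x$.

Denote the chain by $\xi_t$ and its cell by $X_t$. Its law in environment $\omega$, started at time $t$ from $\xi$ or from $\nu_x$, is $P_\omega^{t,\xi}$ or $P_\omega^{t,x}$. Put $P_\omega=P_\omega^{0,0}$. The symbols $\mathbb P,\mathbb E,\|\cdot\|_p$ also refer to the joint (annealed) law. Let $\mathcal F_t=\sigma(\omega_{s,x}:s<t)$.

We assume the following, uniformly in $\omega,t,\xi$.

**(A1) Moments.** All moments of $X_{t+1}-X_t$ under $P_\omega^{t,\xi}$ are bounded.

**(A2) Locality.** For every $p$, changing $\omega$ at distance greater than $R$ from $[\xi]$ changes $P_t(\xi,\cdot)$ by at most $C_pR^{-p}$ in total variation.

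**(A3) Ellipticity.** There are a compact convex set $K$ and $\kappa\in(0,1)$ such that $E_\omega^{t,\xi}(X_{t+1}-X_t)\in K$, and
$$P_t(\xi,\cdot)\ge\kappa\,\nu_{[\xi]+z}\quad\text{for all }z\in\mathbb Z^d\text{ with }\operatorname{dist}(z,K)\le3.$$

**(M) Time mixing.** Let $|f|,|g|\le1$. If $f$ is $\mathcal F_0$-measurable and $g$ depends on a finite set $D$ of sites with times at least $\ell$, then
$$|\operatorname{Cov}(f,g)|\le C(\#D)^Ce^{-c\ell}.$$

A uniformly elliptic lazy nearest-neighbour walk satisfies (A3) after grouping a fixed number of steps. One conclusion uses a further, weak assumption.

**(S) Spatial decay.** For some $C,c>0$, if $|f|\le1$ depends on $[0,R]\times[-R,R]^d$, its covariance with its spatial translate by $z$ is at most $CR^C(1+|z|)^{-c}$ in absolute value.

### 1.3. Results

Given $v$, put $Y_t=X_t-tv$, interpolate linearly, and define
$$Y^{(n)}(t)=n^{-1/2}Y_{nt},\qquad H_s(t,\cdot)=E_\omega^{t,\cdot}(Y_{t+s}-Y_t).$$
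Write $\mathrm{BM}(\Sigma)$ for Brownian motion with covariance $\Sigma$.

**Theorem 1.** Assume (A1)–(A3) and (M). There are a deterministic vector $v$, a positive definite matrix $\Theta$ and a positive semidefinite matrix $\Gamma$ with the following properties.

(a) Almost surely $X_n/n\to v$, and $|\mathbb EX_n-nv|\le n^{o(1)}$. Under the annealed law, $Y^{(n)}\Rightarrow\mathrm{BM}(\Theta+\Gamma)$.

(b) The $P_\omega$-law of $Y^{(n)}-E_\omega Y^{(n)}$ converges in probability to $\mathrm{BM}(\Theta)$. Moreover $E_\omega Y^{(n)}\Rightarrow\mathrm{BM}(\Gamma)$, and this noise is common to all starting points:
$$\sup_z\|H_n(0,z)-H_n(0,0)\|_2=o(\sqrt n).$$

(c) If $\mathbb P$ is ergodic under spatial shifts, then $\Gamma=0$.

(d) If (S) holds, then $\Gamma=0$, and for almost every $\omega$ we have $Y^{(n)}\Rightarrow\mathrm{BM}(\Theta)$ under $P_\omega$.

**Corollary 2.** Let a continuous-time walk on $\mathbb Z^d$ jump from $x$ to $x+z$ at rate $r(\eta_t(x+\cdot),z)$. Suppose that $r$ depends on a fixed finite set of coordinates, that $\inf_\eta r(\eta,\pm e_i)>0$, and that $\sum_z|z|^p\sup_\eta r(\eta,z)<\infty$ for all $p$.

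(i) Conclusions (a)–(c) hold for every stationary, translation-invariant Markov environment $\eta$ with exponential $L^2$ decay, in particular for one with a spectral gap. For finite-range spin systems with bounded rates and a product stationary law, (d) then holds too. This includes the East and FA-1f models at every density.

(ii) Conclusions (a)–(d) hold for the contact process in its upper invariant law, for every $d\ge1$ and every $\lambda>\lambda_c$.

**Theorem 3.** In (1), let $a$ be a probability density with all moments finite, and let $0<\alpha_1\le\mu\le\alpha_2$. Assume that the law of $\mu$ is invariant under $(x,y,t)\mapsto(x+z,y+z,t+s)$ for $z\in\mathbb Z^d$ and $s\in\mathbb R$. Assume that its strong mixing coefficient in time decays exponentially, or merely that the time-reversed field satisfies (M).

Then there are $v$, $\Theta>0$ and $\Gamma\ge0$ such that, for every $u_0\in L^2(\mathbb R^d)$ and $T>0$,
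$$u^\varepsilon(x-vt/\varepsilon,t)\Rightarrow u^0(x+B_t,t)\quad\text{in }L^2((0,T)\times\mathbb R^d).$$
Here $\partial_tu^0=\frac12\Theta:\nabla^2u^0$, $u^0(\cdot,0)=u_0$, and $B$ is $\mathrm{BM}(\Gamma)$. Thus the limit solves
$$du=\tfrac12(\Theta+\Gamma):\nabla^2u\,dt+\nabla u\cdot dB.$$
If $\mu$ is spatially ergodic, then $\Gamma=0$ and the convergence to $u^0$ holds in mean square.

Theorem 3 removes periodicity, but requires faster mixing and more moments than [PZ]. Some strong mixing rate is necessary in Theorem 1.

**Theorem 4.** For some $\beta>0$ there is a bounded-range walk on $\mathbb Z^2$ that satisfies (A1)–(A3), satisfies (M) with $e^{-c\ell}$ replaced by $e^{-\ell^\beta}$, and has no deterministic almost sure velocity.

In particular, polynomial decoupling in time, which suffices for the law of large numbers in dimension one, does not suffice in dimension two. The example is not spatially mixing. We do not settle the case of polynomial mixing in both space and time.

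### 1.4. Method

Decoupling a path of length $n$ requires a time gap $\ell$ of order at least $\log n$. Forcing the walk along a fixed path through the gap, as in [CZ], costs $\kappa^\ell$, which may be a large power of $n$. We show that forcing only a well-chosen endpoint typically costs $e^{-o(\ell)}$. The martingale energy identity then bounds the gradients of solutions under $\mathbb P$ itself, without an invariant measure for the environment seen from the walker.

The subadditivity argument is modelled on quenched large deviations [V]. The telescoping energy bound resembles the entropy method of [BDKY]. The use of the quenched mean follows [RS].

We use the martingale invariance principle [H] in this form: a martingale difference array converges to $\mathrm{BM}(\Sigma)$ if its accumulated conditional covariances converge in probability to $t\Sigma$ and the sum of its fourth moments tends to zero.

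## 2. Crossing a time gap cheaply

Fix $z_0\in\mathbb Z^d$ with $\operatorname{dist}(z_0,K)\le1$. Write $P_{s,t}$ for the kernel from time $s$ to $t$. Rounding a straight line and using (A3) gives, for $y\in\mathbb Z^d$,
$$P_{t,t+k}(\xi,\cdot)\ge\kappa^k\nu_{[\xi]+y}\quad\text{if }\operatorname{dist}(y/k,K)\le2.\tag{2}$$
By (A1), (A2) and step-by-step coupling, changing the environment outside distance $R$ from the starting cell changes the law of an $s$-step path by at most $C_p(s/R)^p$.

**Lemma 5.** There are $\delta_\ell\downarrow0$, points $y_\ell\in\mathbb Z^d$ and events $\mathcal E_\ell$ with the following properties for large $\ell$. The event $\mathcal E_\ell$ depends on at most $\ell(2\ell+1)^d$ sites, all with times in $[0,\ell)$, and $\mathbb P(\mathcal E_\ell^c)\le\ell^{-5d}$. On $\mathcal E_\ell$,
$$P_{0,\ell}(\xi,\cdot)\ge e^{-\delta_\ell\ell}\nu_{y_\ell+e}\qquad\text{for }[\xi]=0,\quad e\in\{0,e_1,\dots,e_d\}.$$

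*Proof.* Define $\pi(s,x;t,y)=\kappa P_\omega^{s,x}(X_{t-1}=y-z_0)$. Then $\nu_xP_{s,t}\ge\pi(s,x;t,y)\nu_y$, so $\pi$ is supermultiplicative.

Let $u$ be rational with $\operatorname{dist}(u,K)\le1$. Along the multiples $m$ of a suitable large integer, (2) gives $\pi(0,0;m,mu)\ge\kappa^m$. By (M), every shift with a nonzero time component is mixing. Kingman's theorem therefore gives a deterministic limit
$$I(u)=\lim_m-m^{-1}\log\pi(0,0;m,mu)\quad\text{a.s. and in }L^1.$$

We claim that $\inf I=0$. Fix $\delta\in(0,1/2)$ and a finite set $Q$ of rational points within Hausdorff distance $\delta/2$ of $K$. Put $k=\lceil\delta m\rceil$ and $m'=m-1-k$. The position $X_{m'}$ is a point of $m'K$ plus a martingale of variance $O(m)$. Hence, for large $m$ and every $\omega$, some $u\in Q$ satisfies
$$P_\omega(|X_{m'}-m'u|\le\delta m)\ge(2\#Q)^{-1}.$$
From any such position, (2) leads to $mu-z_0$ in $k$ steps. Thus
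$$\max_{u\in Q}\pi(0,0;m,mu)\ge\kappa^{k+1}/(2\#Q).$$
It follows that $\min_QI\le\delta\log(1/\kappa)$, which proves the claim.

Given $\delta>0$, we can now fix $m,y$ such that $Z=-\log\pi(0,0;m,y)$ is bounded and $\mathbb EZ\le\delta m$. Write $\ell=km+r$ with $2\le r\le m+1$. Let $Z'$ be $Z$ with the environment outside distance $\ell$ replaced by a fixed value. Then $\|Z-Z'\|_\infty\to0$. Let $Z'_j$, $0\le j<k$, be its translates by $(1+jm,z_0+jy)$.

Expand the $2p$-th moment of $\sum_j(Z'_j-\mathbb EZ')$. A term with an index at distance more than $\sqrt k$ from all the others is $O(\ell^Ce^{-c\sqrt k})$, by two applications of (M). There are $O(k^{3p/2})$ other terms. Consequently the event $\mathcal E_\ell=\{\sum_jZ'_j\le2\delta\ell\}$ fails with probability $O(\ell^{-p/2})$, for every $p$.

Take one step $z_0$, then the $k$ blocks, then $r-2$ steps $z_0$, and finally a step $z_0+e$. On $\mathcal E_\ell$ this gives the asserted inequality with $y_\ell=ky+rz_0$ and constant $e^{-3\delta\ell}$, for large $\ell$. Let $\delta$ decrease to zero sufficiently slowly. ∎

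**Conventions.** At scale $n$, choose $\ell=\ell_n\le(\log n)^2$ so that
$$\ell/\log n\to\infty,\qquad\delta_\ell\ell=o(\log n).$$
Times and horizons at scale $n$ are at most a fixed multiple of $n$. We write $A\lesssim B$ for $A\le n^{o(1)}B$, uniformly in these times, in sites, and in the test functions introduced below. The notation $O(n^{-\infty})$ means $O(n^{-p})$ for every $p$.

Call a family of functions of $\omega$ *tame after time $t$* if each member is bounded by $n^C$ and is uniformly within $O(n^{-\infty})$ of a function of at most $n^C$ sites with times at least $t$. Quenched expectations of polynomially bounded functions of increments, for walks started at or after time $t$, are tame after $t$: localize to distance $n^2$. Products and moduli preserve tameness. So do the sums with rapidly decaying spatial weights used below.

Put $\mathcal G_t=\mathcal F_t\vee\sigma(\xi_0,\dots,\xi_t)$.

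**Lemma 6.** Let $(Z(x))_x$ be tame after $t+\ell$, and put $\bar Z(x)=\mathbb EZ(x)$. For $t'\le t$,
$$\big\|\mathbb E[Z(X_{t'})\mid\mathcal G_t]-\bar Z(X_{t'})\big\|_2=O(n^{-\infty}).$$
The same holds for families $Z(x,x')$ and two walks that are independent given $\omega$, uniformly in their starting cells.

*Proof.* The conditional law of the path up to time $t$, given $\omega$, is $\mathcal F_t$-measurable. Hence $\mathbb E[Z(x)\mid\mathcal G_t]=\mathbb E[Z(x)\mid\mathcal F_t]$. By (M), this differs from $\bar Z(x)$ by $O(n^{-\infty})$ in $L^1$, and therefore in $L^2$. Sum over $|x|\le n^2$. The remaining positions have probability $O(n^{-\infty})$. The proof for two walks is identical. ∎

## 3. The gradient estimate

Our test functions are
$$F(x)=\theta\cdot x\quad(|\theta|=1),\qquad F(x)=(e^{ik\cdot x}-1)/|k|\quad(k\ne0).$$
They are uniformly Lipschitz, and $F(x+y)=F(x)+\chi(x)F(y)$ with $|\chi|=1$. For a terminal time $T$, put
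$$u(t,\xi)=E_\omega^{t,\xi}F(X_T),\qquad U(t,x)=E_\omega^{t,x}F(X_T),$$
$$\nabla U(t,x)=\sum_i|U(t,x+e_i)-U(t,x)|.$$
We have $\nabla U(T-s,x)\le C(1+s)$. The norm $\gamma(s)=\|\nabla U(T-s,x)\|_2$ does not depend on $T$ or $x$.

We first control $u$ by $\nabla U$. Set
$$q_j(z)=\sup_{\omega,t,\xi}P_\omega^{t,\xi}(|X_{t+j}-X_t|\ge|z|-1)\le C_p\Big(1+\frac{|z|}{1+j}\Big)^{-p}.$$
Realize each step using an independent coin of success probability $\kappa$, which on success places the walk according to $\nu_{X_t+z_0}$. Let $\tau$ be the number of steps to the first success, capped at $T-t$. Then $u(t,\xi)=E_\omega^{t,\xi}U(t+\tau,X_{t+\tau})$, and the law of $\tau$ does not depend on $\xi$.

Compare the starts $\xi$ and $\nu_x$, where $x=[\xi]$. Using
$$|U(t,y)-U(t,x)|\le\sum_{|z|\le|y-x|}\nabla U(t,x+z)$$
and Cauchy–Schwarz for the joint probabilities of $\tau$ and the displacement, we get
$$|u(t,\xi)-U(t,x)|\le w(t,x):=C\sum_{j=0}^{T-t}\sum_z(1-\kappa)^{j/2}q_j(z)^{1/2}\nabla U(t+j,x+z).$$
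Take $C\ge1$, so that $w\ge\nabla U$. Define
$$W(t,x)=2\sum_zq_\ell(z)w(t,x+z),\qquad g(s)=\|W(T-s,x)\|_2.$$
The Markov property gives, for $|[\xi]-x|\le1$ and $t+\ell\le T$,
$$|u(t,\xi)-U(t+\ell,x)|\le W(t+\ell,x),\qquad\nabla U(t,x)\le2dW(t+\ell,x).\tag{3}$$
Minkowski's and Young's inequalities give
$$\sum_{s\le m}g(s)^2\le C\ell^{2d}\sum_{s\le m}\gamma(s)^2.\tag{4}$$
By (3) and Lemma 6,
$$\|u(t,\xi_t)-U(t+\ell,X_t)\|_2\le g(T-t-\ell)+O(n^{-\infty}).\tag{5}$$

**Proposition 7.** With $V_n=\mathbb E\operatorname{Var}_\omega F(X_n)$,
$$\sum_{s\le n}\gamma(s)^2\lesssim1+V_n.$$

*Proof.* Take $T=n$. Since $u(t,\xi_t)$ is a quenched martingale, the numbers
$$D_t=\mathbb E|u(t+\ell,\xi_{t+\ell})-u(t,\xi_t)|^2$$
satisfy $\sum_{t\le n-\ell}D_t\le\ell V_n$.

Fix $t\le n-2\ell$. Put $s=n-t-\ell$ and $Z=\nabla U(t+\ell,X_t+y_\ell)$. Lemma 6 gives $\mathbb EZ^2=\gamma(s)^2+O(n^{-\infty})$.

Let $\mathcal E(t,x)$ be the translate of $\mathcal E_\ell$ by $(t,x)$, and write $\mathcal E=\mathcal E(t,X_t)$. By Lemma 5 and Jensen's inequality, for $e\in\{0,e_1,\dots,e_d\}$,
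$$\mathbb E\big[1_{\mathcal E}|U(t+\ell,X_t+y_\ell+e)-u(t,\xi_t)|^2\big]\le e^{\delta_\ell\ell}D_t.$$
Therefore $\mathbb E[1_{\mathcal E}Z^2]\lesssim D_t$.

For $t\ge\ell$, Lemma 6 and (A1) give
$$\mathbb P(\mathcal E^c)\le\mathbb P(|X_t-X_{t-\ell}|>\ell^2)+\sum_{|z|\le\ell^2}\mathbb P\big(\mathcal E(t,X_{t-\ell}+z)^c\big)\le C\ell^{-3d}.$$
For $t<\ell$ the same bound follows using $X_0=0$.

The event $\mathcal E$ belongs to $\mathcal G_{t+\ell}$, and $Z\le2dW(t+2\ell,X_t+y_\ell)$ by (3). Another application of Lemma 6 yields
$$\mathbb E[1_{\mathcal E^c}Z^2]\le C\ell^{-3d}g(s-\ell)^2+O(n^{-\infty}).$$
Sum over $t$ and use (4):
$$\sum_{s\le n-\ell}\gamma(s)^2\le C\ell^3+n^{o(1)}V_n+C\ell^{-d}\sum_{s\le n-\ell}\gamma(s)^2.$$
For large $n$ the last term is absorbed. The remaining $\ell$ values of $s$ are covered by $\gamma(s)\le2dg(s-\ell)$ and (4). ∎

For linear $F$, stationarity gives $\mathbb E[U(t,x+e_i)-U(t,x)]=\theta_i$. Hence $\gamma(s)\ge1$, and Proposition 7 implies
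$$\mathbb E\operatorname{Var}_\omega(\theta\cdot X_n)\ge n^{1-o(1)}.\tag{6}$$

## 4. Velocity, moments and restarting

**Proposition 8.** There is $v\in\mathbb R^d$ such that
$$\|\mathbb E[Y_{t+s}-Y_t\mid\mathcal G_t]\|_2\lesssim1,\tag{7}$$
$$\|Y_{t+s}-Y_t\|_4\lesssim\sqrt s.\tag{8}$$
Moreover, for all test functions and $m\ge1$,
$$\sum_{s\le m}\big(\gamma(s)^2+g(s)^2\big)\lesssim m.\tag{9}$$

*Proof.* First take $F(x)=\theta\cdot x$. Put $m_s=\mathbb EF(X_s)$, $V=\operatorname{Var}F(X_n)\ge V_n$, and
$$\rho(s)=\max_{t\le n-s}\big\|\mathbb E[F(X_{t+s}-X_t)\mid\mathcal G_t]-m_s\big\|_2.$$
For $s<\ell$ we have $\rho(s)\le C\ell$. For $s\ge\ell$, (5) and Lemma 6 give $\rho(s)\le C\ell+g(s-\ell)$. Thus, by Proposition 7 and (4),
$$\sum_{s\le n}\rho(s)^2\le\Lambda(n+V),\qquad1\le\Lambda=n^{o(1)}.$$

Consider the Doob martingale
$$\mathbb E[F(X_n)\mid\mathcal G_t]=F(X_t)+m_{n-t}+r_t,\qquad\|r_t\|_2\le\rho(n-t).$$
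Sample it at the times in one residue class modulo $b$, and at $n$. Orthogonality of increments, followed by averaging over the class, gives
$$V\le Cnb+\frac Cb\sum_{s\le n}\rho(s)^2\le Cnb+\frac{C\Lambda}b(n+V).$$
Taking $b=\lceil2C\Lambda\rceil$ proves $V\lesssim n$. All test functions are uniformly Lipschitz, so $V_n\lesssim n$ for all of them. Proposition 7 at scale $m$, together with (4), now proves (9). In particular, $\sum_{s\le m}\rho(s)^2\lesssim m$.

Let $s=s_1+s_2$. By the tower property, $\mathbb E[F(X_{t+s}-X_t)\mid\mathcal G_t]$ is within $\rho(s_1)+\rho(s_2)$ of $m_{s_1}+m_{s_2}$ in $L^2$. Taking expectations at $t=0$, we obtain
$$|m_s-m_{s_1}-m_{s_2}|\le\rho(s_1)+\rho(s_2),\qquad\rho(s)\le2\rho(s_1)+2\rho(s_2).$$
Averaging the second inequality over $s_1$ gives $\rho(s)\lesssim1$.

The additivity defect of $m_s$ is therefore $O(s^\epsilon)$ for every $\epsilon>0$. By the de Bruijn–Erdős form of Fekete's lemma, $m_s/s$ converges. Its limit is linear in $\theta$; call it $\theta\cdot v$. Summing the defects along $s,2s,4s,\dots$ gives $|m_s-s\theta\cdot v|\le C_\epsilon s^\epsilon$. This proves (7).

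The conditional expectation in (7) is bounded pointwise by $Cs$. Its squared $L^4$ norm is thus at most $\Lambda's$, with $1\le\Lambda'=n^{o(1)}$. Let $Q(s)$ be the largest squared $L^4$ norm of an increment of $Y$ of length at most $s$ inside $[0,n]$. Split such an interval into $k$ pieces and apply Burkholder's inequality to the Doob martingale of the increment. This gives
$$Q(k^j)\le Ck\big(Q(k^{j-1})+\Lambda'k^j\big).$$
With $k=\lceil n^\epsilon\rceil$, at most $1+1/\epsilon$ iterations yield $Q(s)\le C_\epsilon k^2\Lambda's$. Since $\epsilon$ is arbitrary, (8) follows. ∎

The law of large numbers follows from (8) and Borel–Cantelli. The bound on $\mathbb EX_n-nv$ follows from (7).

**Lemma 9 (restarting).** Let $f_s(t,\cdot)=E_\omega^{t,\cdot}F(Y_{t+s}-Y_t)$. For $s\ge1$,
$$\|f_s(t,\xi_t)-f_s(t+\ell,X_t)\|_2\lesssim s^{1/4},\tag{10}$$
$$\|f_s(0,e_i)-f_s(0,0)\|_2\lesssim s^{1/4}.\tag{11}$$

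*Proof.* By (9), some $s'\in[s,s+\sqrt s]$ has $\gamma(s')+g(s')\lesssim s^{1/4}$.

By (8), replacing $f_s(t,\xi_t)$ with $f_{s'+\ell}(t,\xi_t)$ costs $\lesssim s^{1/4}$ in $L^2$. By (8) and Lemma 6, so does replacing $f_s(t+\ell,X_t)$ with $f_{s'}(t+\ell,X_t)$. The two new quantities have the same terminal time $T=t+\ell+s'$. They differ by at most $C\ell+|u(t,\xi_t)-U(t+\ell,X_t)|$, so (5) proves (10).

For (11), change the horizon to $s'$ and use $\|f_{s'}(0,e_i)-f_{s'}(0,0)\|_2\le C+\gamma(s')$. ∎

## 5. The limiting covariances

Fix $|\theta|=1$, and define
$$h_s=\theta\cdot H_s,\qquad\sigma_s=s^{-1}\mathbb E(\theta\cdot Y_s)^2,\qquad c_s(z)=s^{-1}\mathbb E[h_s(0,0)h_s(0,z)].$$
For $B=\theta\cdot(Y_{t+s}-Y_t)$, we claim that
$$\|\mathbb E[B^2\mid\mathcal G_t]-s\sigma_s\|_1\lesssim s^{5/6},\qquad\|\mathbb E[h_s(t,\xi_t)^2\mid\mathcal G_t]-sc_s(0)\|_1\lesssim s^{3/4}.\tag{12}$$
The second bound follows from (8), (10) and Lemma 6. For the first, use
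$$|B^2-2\lambda^{-2}(1-\cos\lambda B)|\le\lambda^2B^4$$
and apply (10) and Lemma 6 with $k=\lambda\theta$. The error is $\lesssim s^{1/4}/\lambda+\lambda^2s^2$. Choose $\lambda=s^{-7/12}$.

Let $\xi'$ be a second walk, started from $\nu_z$ and independent of $\xi$ given $\omega$.

**Lemma 10.** Fix $L\ge2$. For $N^2\le n\le N^L$ and $M=\lfloor n/N\rfloor$, uniformly in $z$,
$$\sigma_n=\sigma_N+O(N^{-1/7}),\qquad c_n(z)=\frac1M\sum_{j<M}\mathbb E\,c_N(X'_{jN}-X_{jN})+O(N^{-1/7}).\tag{13}$$

*Proof.* By (8), replacing $n$ with $MN$ costs $\lesssim\sqrt{N/n}$. Put $\eta_j=E_\omega h_N(jN,\xi_{jN})$, and define $\eta'_j$ similarly. These variables are $\mathcal F_{(j+1)N}$-measurable and have $L^2$ norm $\lesssim\sqrt N$. By (7),
$$\Big\|\mathbb E\Big[\sum_{j<i<M}\eta'_i\Bigm|\mathcal F_{(j+1)N}\Big]\Big\|_2\lesssim1,$$
and likewise without primes. Therefore
$$\Big|MNc_{MN}(z)-\sum_{j<M}\mathbb E\eta_j\eta'_j\Big|\lesssim M\sqrt N.\tag{14}$$
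This estimate requires only $MN=O(n)$.

Next, $\mathbb E\eta_j\eta'_j=\mathbb E[h_N(jN,\xi_{jN})h_N(jN,\xi'_{jN})]$. By (10) and Lemma 6, this equals $N\mathbb Ec_N(X'_{jN}-X_{jN})$ up to an error $\lesssim N^{3/4}$. This proves the second formula. For the first, expand the square of the sum of block increments. Use (7) for the cross terms and (12) for the diagonal terms. ∎

Set $N_i=2^{2^i}$. Since $c_N(z)\le c_N(0)$, Lemma 10 shows that $c_{N_i}(0)$ decreases up to summable errors. It therefore converges, as does $\sigma_{N_i}$. For $N_i\le n<N_{i+1}$, the lemma also gives
$$c_{N_{i+2}}(0)-o(1)\le c_n(0)\le c_{N_{i-1}}(0)+o(1),\qquad\sigma_n=\sigma_{N_{i-1}}+o(1).$$
Both full sequences thus converge. By polarization, there are matrices $\Gamma\ge0$ and $\Theta$ with
$$c_n(0)\to\theta\cdot\Gamma\theta,\qquad\sigma_n-c_n(0)\to\theta\cdot\Theta\theta.$$
By (13) and (6), for large $i$,
$$\theta\cdot\Theta\theta\ge\sigma_{N_i}-c_{N_i}(0)-CN_i^{-1/7}\ge N_i^{-o(1)}-CN_i^{-1/7}>0.$$
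Hence $\Theta$ is positive definite.

## 6. The invariance principles

It suffices to work on $[0,1]$. Take $N=\lfloor n^{3/4}\rfloor$ and $M=\lceil n/N\rceil$. Write
$$B_j=Y_{(j+1)N}-Y_{jN},\qquad A_j=H_N(jN,\xi_{jN}),$$
and decompose
$$B_j=(B_j-A_j)+(A_j-E_\omega A_j)+E_\omega A_j.$$

By (8) and dyadic chaining, the oscillation of $Y$ on one block has $L^4$ norm $\lesssim\sqrt N$. The maximum over blocks has norm $\lesssim M^{1/4}\sqrt N\lesssim n^{7/16}$. The same holds for $E_\omega Y$. We may therefore consider only block endpoints.

**First term.** The $B_j-A_j$ are martingale differences under $P_\omega$. Let $Z_j$ be their quenched conditional variances in direction $\theta$. Then $Z_j$ is $\mathcal G_{(j+1)N}$-measurable and $\|Z_j\|_2\lesssim N$. By (12) and Doob's inequality,
$$\mathbb E\max_{k\le M}\Big|\sum_{j<k}Z_j-kN(\sigma_N-c_N(0))\Big|\lesssim N\sqrt M+MN^{5/6}\lesssim n^{7/8}.$$
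Also $\sum_j\mathbb E|B_j-A_j|^4\lesssim n^{7/4}$. After normalization, these errors and the block oscillations are summable along dyadic $n$. The martingale invariance principle gives
$$n^{-1/2}\sum_{j<nt/N}(B_j-A_j)\Rightarrow\mathrm{BM}(\Theta)\quad\text{under }P_\omega,\text{ for a.e. }\omega,\text{ along dyadic }n.\tag{15}$$

**Second term.** By (7), the conditional expectations of $A_j$ and $E_\omega A_j$ given $\mathcal G_{jN}$ have $L^2$ norm $\lesssim1$. Moreover,
$$\mathbb E\big(\theta\cdot(A_j-E_\omega A_j)\big)^2=\mathbb E(\theta\cdot A_j)^2-\mathbb E\eta_j^2.$$
Subtract the conditional expectations and apply Doob's inequality. With (12), and (14) at $z=0$, we obtain
$$\frac1n\mathbb E\max_{k\le M}\Big|\sum_{j<k}\theta\cdot(A_j-E_\omega A_j)\Big|^2\le C|c_N(0)-c_{MN}(0)|+Cn^{-c}\to0.\tag{16}$$
The same argument gives
$$\frac1n\mathbb E\max_{k\le M}\Big|\sum_{j<k}\theta\cdot A_j\Big|^2\le Cc_N(0)+Cn^{-c}.\tag{17}$$

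**Third term.** By (8) and (12), the annealed martingale with differences $A_j-\mathbb E[A_j\mid\mathcal G_{jN}]$ converges after rescaling to $\mathrm{BM}(\Gamma)$. The subtracted terms have total $L^2$ norm $\lesssim M$, which is negligible. Since $E_\omega Y_{kN}=\sum_{j<k}E_\omega A_j$, (16) gives $E_\omega Y^{(n)}\Rightarrow\mathrm{BM}(\Gamma)$.

Equations (15) and (16) give the quenched assertion of (b) along dyadic $n$. It extends to all $n$ because
$$Y^{(n)}(t)=b^{-1/2}Y^{(2^k)}(bt),\qquad b=n/2^k\in(1/2,1].$$
The limiting conditional law is deterministic, so $Y^{(n)}-E_\omega Y^{(n)}$ and $E_\omega Y^{(n)}$ are asymptotically independent. This completes (a).

## 7. Identification of the noise

Write $c_N(z)=\int e^{ik\cdot z}\mathfrak m_N(dk)$, where $\mathfrak m_N$ is a positive measure on $[-\pi,\pi)^d$. By (11), $\int|k|^2d\mathfrak m_N\le N^{-1/2+o(1)}$. Hence
$$\mathfrak m_N(|k|>N^{-1/8})=O(N^{-1/7}).\tag{18}$$

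Put $\varphi_t(k)=E_\omega e^{ik\cdot Y_t}$. Fix $L$ and let $N^2\le n\le N^L$. We claim that $\|\varphi_t(k)\|_2\to0$ uniformly for
$$n^{3/4}\le t\le n,\qquad n^{-1/3}\le|k|\le N^{-1/8}.$$
Indeed, fix $R$ and put $s=\lceil R|k|^{-2}\rceil$. Then $s\le t$ for large $n$. Conditioning at time $t-s$ and applying (10) and Lemma 6 gives
$$\|\varphi_t(k)\|_2\le\|\varphi_s(k)\|_2+n^{o(1)}|k|s^{1/4}+o(1).$$
The middle term tends to zero. By the quenched limit in Section 6 and $\Theta>0$, the first term is at most $e^{-cR}+o(1)$. Letting $R\to\infty$ proves the claim.

For $z=0$ we have $\mathbb Ec_N(X'_t-X_t)=\int\|\varphi_t(k)\|_2^2\,\mathfrak m_N(dk)$. Thus (13) and (18) give, with $\epsilon_N\to0$,
$$c_n(0)\le\mathfrak m_N(|k|<n^{-1/3})+\epsilon_N\mathfrak m_N(|k|\ge n^{-1/3})+O(N^{-1/7}).\tag{19}$$

**Completion of (b).** Apply (19) with $N=N_i$ and $n=N_{i+4}=N^{16}$. For large $i$,
$$p_i:=\mathfrak m_{N_i}(|k|\ge N_i^{-5})\le2\big(c_{N_i}(0)-c_{N_{i+4}}(0)\big)+O(N_i^{-1/7}).$$
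The right side telescopes, so $\sum_ip_i<\infty$. Furthermore,
$$|c_{N_i}(z+y)-c_{N_i}(z)|\le2p_i+C|y|N_i^{-5}.$$
In (13) with $n=N_{i+1}$, the variable $X'_{jN}-X_{jN}-z$ has mean modulus $O(N_i^2)$. Therefore
$$\sup_z|c_{N_{i+1}}(z)-c_{N_i}(z)|\le2p_i+O(N_i^{-1/7}).$$
So $c_{N_i}$ converges uniformly. By (11), its limit is the constant $\theta\cdot\Gamma\theta$. Another application of (13) gives
$$\sup_z|c_n(z)-\theta\cdot\Gamma\theta|\to0.\tag{20}$$
This proves the last assertion of (b).

**Proof of (c).** Under spatial ergodicity, the Cesàro mean of $c_n(z)$ over $z$ equals $n^{-1}(\mathbb Eh_n(0,0))^2$. This tends to zero by (7). Hence (20) gives $\Gamma=0$.

**Proof of (d).** Localize $h_N$ to distance $N^2$. Then (S) and (7) give, with some $c\in(0,1)$,
$$|c_N(z)|\le CN^{-1/2}+CN^C(1+|z|)^{-c}.$$
Average $c_N(z-z')$ over $z,z'$ in a cube whose side is a small constant times $1/r$. This yields
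$$\mathfrak m_N(|k|<r)\le CN^{-1/2}+CN^Cr^c.$$
Take $N=\lceil n^{1/L}\rceil$ with $L$ large and fixed. Then (19) becomes
$$c_n(0)\le\epsilon_Nc_N(0)+O(N^{-1/7}).$$
Thus $x_n=(\log n)^2c_n(0)$ satisfies $x_n\le L^2\epsilon_Nx_N+o(1)$, and is bounded. In particular $\Gamma=0$, and the right side of (17) is summable along dyadic $n$. Together with (15), this proves the almost sure invariance principle along dyadic $n$, and hence along all $n$. Theorem 1 is proved. ∎

We record one further consequence. Uniformly in $t,s\le n$ and $y\in\mathbb Z^d$,
$$\|H_{t+s}(0,0)-H_t(0,0)-H_s(t,y)\|_2=o(\sqrt n).\tag{21}$$
Indeed, $H_{t+s}(0,0)-H_t(0,0)=E_\omega H_s(t,\xi_t)$. Replace $H_s(t,\xi_t)$ with $H_s(t+\ell,X_t)$ by (10). Replace this with $H_s(t+\ell,y)$ by Lemma 6 and (20). Finally, replace that with $H_s(t,y)$ by (10) for the walk started at $(t,y)$.

## 8. Applications

### Proof of Corollary 2

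Let $\omega_{t,x}$ record the jump rates at $x$ during $[t,t+1)$. Construct the walk by thinning Poisson proposals of rates $\sup_\eta r(\eta,z)$. The total length proposed in unit time has all moments. This gives (A1) and (A2), and controls the motion between integer times. Assumption (A3) holds with $K$ a large cube.

Exponential $L^2$ decay and the Markov property give (M) directly. For a finite-range spin system with bounded rates and product stationary law, finite speed of propagation gives (S). The East and FA-1f models have a spectral gap at every density in $(0,1)$ [CMRT].

For the contact process, let $\eta'$ start from the fully infected state at time zero and use the same graphical construction as $\eta$. It is independent of the past. By duality,
$$\mathbb P(\eta_t(x)\ne\eta'_t(x))=\mathbb P(t<\tau<\infty),$$
where $\tau$ is the extinction time from one site. For every $\lambda>\lambda_c$, this is at most $Ce^{-ct}$ [L, Theorem I.2.30]. A discrepancy persists for one time unit with probability bounded below. The same bound therefore holds for a discrepancy at any time in $[t,t+1]$, and a union bound proves (M).

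For (S), start $\eta'$ at time $-c'|z|$, with $c'$ small, and use finite speed of propagation. ∎

### Proof of Theorem 3

Let $\xi$ jump from $x$ to $y$ at time $r$ with rate density $a(x-y)\mu(x,y;-r)$. Then
$$u^\varepsilon(x,t)=E_\omega^{-t/\varepsilon^2,\,x/\varepsilon}u_0(\varepsilon\xi_0).$$
Let $\omega_{n,x}$ record the rates out of cell $x$ during $[n,n+1)$. Thinning gives (A1) and (A2), and (M) holds by assumption.

**Ellipticity.** Put $\check a(z)=a(-z)$. The instantaneous drift belongs to the compact convex set
$$K_0=\Big\{\int z\check a(z)m(z)dz:\alpha_1\le m\le\alpha_2\Big\}.$$
Hyperplanes are null sets. Thus any nonzero linear form that is nonnegative on the essential support of $\check a$ is positive on $K_0$. By separation and compactness, $K_0$ lies in the interior of a cone $\mathcal C$ generated by finitely many support points. Every point of $\mathcal C$ is within a fixed distance $R$ of a finite sum of these points.

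The function $(\check a\wedge1)^{*2}$ is continuous and nonzero. Some convolution power of $\check a\wedge1$ is therefore positive on a ball of radius $R+1$, centred at a point $z_*$. It follows that the continuous function
$$e^{-\alpha_2L}\sum_{j\ge2}\frac{(\alpha_1L)^j}{j!}(\check a\wedge1)^{*j}$$
is positive on $z_*+\mathcal C$. It is a lower bound for the density of the displacement in time $L$.

For a large integer $L$, the set $z_*+\mathcal C$ contains $LK_0+[-5,5]^d$. So (A3) holds for time step $L$, with $K=LK_0+[-1,1]^d$. After rescaling time we may assume $L=1$.

**Smooth data.** Let $u_0\in C_c^\infty$. Put $n=\lceil T/\varepsilon^2\rceil$, $m=\lfloor t/\varepsilon^2\rfloor$, and
$$G^\varepsilon(t)=\varepsilon\big[H_n(-n,0)-H_{n-m}(-n,0)\big].$$
By Theorem 1(b), $G^\varepsilon\Rightarrow\mathrm{BM}(\Gamma)$.

Fix $x$ and $t>0$, and start the walk at time $-t/\varepsilon^2$ from $\xi=(x-vt/\varepsilon)/\varepsilon$. Stop at the first successful coin of Section 3 after time $-m$. Up to a vanishing error, $u^\varepsilon(x-vt/\varepsilon,t)$ is a mixture of the values
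$$E_\omega^{-m+j,\,[\xi]+z}u_0(\varepsilon\xi_0),$$
with weights in $(j,z)$ that are tight uniformly in $\omega$ and $\varepsilon$. For fixed $(j,z)$, Theorem 1(b), stationarity and (21) show that this value differs from $u^0(x+G^\varepsilon(t),t)$ by $o(1)$ in probability. Hence
$$u^\varepsilon(x-vt/\varepsilon,t)-u^0(x+G^\varepsilon(t),t)\to0\quad\text{in probability}.\tag{22}$$

Jensen's inequality, stationarity and summation over starting cells give, for $R$ large in terms of $u_0$,
$$\int_{|x|>R}\mathbb E|u^\varepsilon(x-vt/\varepsilon,t)|^2dx\le C\,\mathbb P\big(\varepsilon|\xi_{t/\varepsilon^2}-\xi_0-vt/\varepsilon^2|>R/2\big)\le CR^{-2}.$$
Here the walk in the middle expression starts from $\nu_0$ at time zero, and we used the boundedness of $\sigma_s$. The tails of the other term in (22) are controlled by tightness of $G^\varepsilon$. By bounded convergence, (22) holds in $L^2(\Omega\times(0,T)\times\mathbb R^d)$.

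**General data.** Evolve Lebesgue measure by the walk, and let $\bar\rho_r$ be the expected density after time $r$. Stationarity shows that $\bar\rho_r$ is periodic with integral one on each cell. It is at most $e^{\alpha_2r}$, and
$$\partial_r\bar\rho\le\alpha_2\check a*\bar\rho-\alpha_1\bar\rho.$$
Split $\check a$ into a bounded compactly supported part and a part of mass at most $\alpha_1/(2\alpha_2)$. Then $\alpha_2\check a*\bar\rho\le C+\frac12\alpha_1\|\bar\rho\|_\infty$, so $\sup_r\|\bar\rho_r\|_\infty<\infty$. By Jensen's inequality,
$$\mathbb E\|u^\varepsilon(t)\|_{L^2}^2\le C\|u_0\|_{L^2}^2.$$
Approximation extends the mean-square form of (22) to all $u_0\in L^2$. The continuous mapping theorem and Theorem 1(c) give the asserted limits. The SPDE follows from Itô's formula. ∎

## 9. Proof of Theorem 4

The construction is a hierarchy of error-correcting mechanisms, in the spirit of Gács [G]. Put
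$$r_k=641^k\quad(k\ge0),\qquad\delta_k=\delta^{2^k}\quad(k\ge1).$$
We first choose $\delta$ small, and then a much smaller noise level $p$.

**The environment.** Let $(J_t)_{t\in\mathbb Z}$ be i.i.d. nonnegative integers with $\mathbb P(J_t\ge k)=\delta_k$ for $k\ge1$. For small $\delta$, $\mathbb E(r_{J_0}-1)<1/4$.

Time is divided into consecutive *epochs*. An epoch starting at $t$ has level $J_t$ and length $r_{J_t}$. Call $t$ *free* if no $s<t$ has $s+r_{J_s}>t$. Free times have positive density. Requiring an epoch to start at each of them defines a stationary partition.

Independently, let $\Phi_0$ be Haar distributed on $\varprojlim\mathbb Z/(2r_k)\mathbb Z$, and let the increments $\Phi_{t+1}-\Phi_t$ be i.i.d. uniform on $\{0,1\}$.

At $(t,x)$, during an epoch of level $k$, put $z=x_1-\Phi_t\bmod2r_k$. Let $\iota\in\{-1,0,1\}$ be the step from $z$ towards the nearest multiple of $r_k$. With probability $1-p$ the walk takes the *intended step*
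$$\big(\Phi_{t+1}-\Phi_t+\iota,\ (-1)^z\big).$$
Otherwise it takes a *noisy step*, uniform on $\{-5,\dots,5\}^2$. Let $\omega_{t,x}$ be this step distribution. The environment is stationary, and (A1)–(A3) hold with $K=[-2,2]^2$.

**Mixing.** The probability that $[0,\ell]$ contains no free time is stretched-exponentially small. To see this, use a union bound for intervals $(s,s+r_{J_s})$ longer than $\ell^{1/3}$, and Hoeffding's inequality for the number of times covered by shorter ones. If there is a free time, the levels after $\ell$ agree with those of a partition restarted at zero. That partition is independent of the past.

Choose $k$ with $r_k\le\ell^{1/4}<r_{k+1}$. Some time in $D$ has level greater than $k$ with probability at most $\#D\sum_{j>k}r_j\delta_j$. Otherwise the environment on $D$ uses $\Phi_\ell$ only modulo $2r_k$. Given the past, this residue is within $Cr_ke^{-c\ell/r_k^2}$ of uniform in total variation. Altogether, the covariance in (M) is at most $C\#D\,e^{-\ell^\beta}$ for some $\beta>0$.

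**Clean epochs.** Put $Z_t=X_t^{(1)}-(\Phi_t-\Phi_0)\in\mathbb Z$. Its steps have size at most six. During a level-$k$ epoch, intended steps move it towards
$$C_k=\{z\in\mathbb Z:z\equiv\Phi_0\bmod r_k\}.$$
These sets are nested.

Give intended steps weight $-1$ and noisy steps weight $6$. Call an epoch of level $k\ge1$ *clean* if its total weight is at most $-r_k/2$ and every subinterval has weight less than $r_{k-1}/8$. For one step, $\mathbb Ep^{-\mathrm{weight}/7}\le1$. The probability that the epoch is not clean is therefore at most
$$r_kp^{r_{k-1}/56}+2^{r_k}p^{r_k/14}\le\delta_k^{10},$$
for small $p$ and all $k\ge1$.

The distance $d_t$ to $C_k$ satisfies $d_{t+1}\le\max(d_t+\text{weight},0)$. A clean epoch thus ends within $r_{k-1}/8$ of $C_k$. If it starts within $3r_k/8$ of $c\in C_k$, it ends within $r_{k-1}/8$ of that same point.

**Runs.** A *$k$-run* consists of the epochs from a given epoch boundary until just before the first epoch of level greater than $k$. For $k\ge1$, it consists of a geometric number of $(k-1)$-runs, of mean $1/\delta_k$, separated by level-$k$ epochs.

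Let $Q_k$ be the supremum, over starting points, of the probability that the displacement of $Z$ is at least $10r_k$ at some epoch end in a $k$-run. We prove by induction that $Q_k\le\delta_{k+1}$. For $k=0$ this follows from $Q_0\le p/\delta_1$.

Call a $(k-1)$-run *clean* if its displacement is at most $r_k/4$ at every epoch end. Failure requires ten successive displacements of size at least $10r_{k-1}$, since the overshoot of each is at most $6r_{k-1}$. By the strong Markov property, failure has probability at most $Q_{k-1}^{10}\le\delta_k^{10}$.

Consequently, all subruns and all level-$k$ epochs in a $k$-run are clean except with probability $2\delta_k^9\le\delta_k^8$. On this event, the first level-$k$ epoch selects a point $c\in C_k$, and every later subrun starts within $r_{k-1}/8$ of $c$. The total displacement stays below $10r_k$, which completes the induction. If the run starts within $r_k/8$ of a point of $C_k$, that point is $c$.

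**Failure of the law of large numbers.** Let $\tau_k$ be the duration of a $k$-run, and put $t_k=\mathbb E\tau_k$. Its geometric structure gives
$$t_k\ge t_{k-1}/\delta_k,\qquad t_k\ge1/(2\delta_{k+1}),\qquad\mathbb E\tau_k^2\le Ct_k^2.$$
Let $b_k$ be the largest expected time with $Z\ne c$ in a $k$-run started within $r_k/8$ of $c\in C_k$. Count separately the exceptional event, the first subrun, the level-$k$ epochs and the later subruns. This gives
$$b_k\le C\delta_k^4t_k+t_{k-1}+\delta_k^{-1}(r_k+b_{k-1}).$$
Hence $b_k/t_k\le b_{k-1}/t_{k-1}+Cr_k\delta_k$. Also $b_0/t_0\le C\sqrt{p/\delta_1}$. For small $\delta$ and $p$, these bounds are all at most $1/10$. The same estimate applies from an arbitrary start, with $c$ the point selected by the first level-$k$ epoch.

While $Z=c$, all intended steps in the second coordinate have the same sign. The second-coordinate displacement $\Delta_k$ of a $k$-run therefore satisfies
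$$\mathbb E|\Delta_k|\ge(1-\tfrac15-6p)t_k\ge t_k/2.$$

Start all these runs at the first epoch boundary at or after time zero. Then $\tau_k\to\infty$ almost surely. If $X_n^{(2)}/n\to0$ almost surely, bounded convergence and Cauchy–Schwarz would give $\mathbb E|\Delta_k|=o(t_k)$, a contradiction.

Finally, add to $\Phi$ the element that is $1$ modulo $2$ and $0$ modulo every $r_k$. This preserves the law of the environment and reflects the second coordinate of the walk. Any deterministic velocity would therefore have second coordinate zero. No such velocity exists. ∎
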